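\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}

\begin{document}

\title[Regularity of curvature minimizing submanifolds]{Partial regularity of curvature minimizing submanifolds in arbitrary dimension and codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We minimize the integral of the squared second fundamental form among compact, oriented, immersed $m$-dimensional submanifolds of $\R^n$ with given boundary, where $2\le m<n$. We prove that every limit of a minimizing sequence is, in the interior, a real analytic immersed submanifold outside a closed set of Hausdorff dimension at most $m-2$. Nothing is assumed about the topology, the multiplicity or the size of the energy. The regularity theorem is local, and there are locally minimizing sequences for which the dimension $m-2$ is attained.
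\end{abstract}

\maketitle

\section{Introduction}

Fix integers $2\le m<n$ and a closed, connected, oriented, embedded $C^1$ submanifold $\gamma\subset\R^n$ of dimension $m-1$. For a positive integer $d$ and $R\in(0,\infty]$, let $\mathbf S_{d,R}(\gamma)$ consist of the compact oriented $m$-manifolds immersed in $\overline{B_R(0)}$ whose boundary is an orientation-preserving $d$-fold covering of $\gamma$. The immersions are $C^1$ up to the boundary and smooth in the interior. They may have any topology and need not be connected. We study the problem of minimizing in this class the curvature energy
\[
\mathcal E(\Sigma)=\int_\Sigma|A|^2\,d\HH^m,
\]
where $A$ is the second fundamental form.

Kuwert and Zhang \cite{KZ} recently introduced oriented curvature varifolds with given oriented boundary and proved a compactness theorem for them. It supplies weak limits of minimizing sequences, and leaves open whether such limits are smooth anywhere. A bound on the energy is of little help here. If $m\ge3$, a sphere, handle or neck of size $r$ has energy of order $r^{m-2}$. Hence a submanifold of small energy can have arbitrarily complicated topology, and its sheets can be joined by a nearly dense set of necks. The support of a curvature varifold of finite mass and energy can fill a ball of $\R^n$.

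Our main result shows that minimization removes all of this outside a set of codimension two.

\begin{theorem}\label{thm:main}
Assume that $\mathbf S_{d,R}(\gamma)\neq\emptyset$, and that $R<\infty$ if $m=2$. Every minimizing sequence for $\mathcal E$ in $\mathbf S_{d,R}(\gamma)$ has a subsequence converging to a compactly supported, integral, oriented curvature varifold $V$ whose boundary covers $\gamma$ $d$ times, in the sense of \cite{KZ}.

For every such limit there is a relatively closed subset $\mathcal S$ of $\Omega=B_R(0)\setminus\gamma$ with
\[
\dim_{\HH}\mathcal S\le m-2
\]
such that, in $\Omega\setminus\mathcal S$, the varifold $V$ is induced by a proper, real analytic immersion which is a critical point of $\mathcal E$. In $\Omega\setminus\mathcal S$ the energy measures of the subsequence converge to that of this immersion. If $m=2$, then $\mathcal S$ is discrete.
\end{theorem}

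For $m\ge3$ no obstacle is needed. The regularity statement comes from a local theorem, which we now formulate. By a \emph{submanifold of} an open set $\Omega\subset\R^n$ we mean an oriented $m$-manifold $\Sigma$ without boundary, together with a smooth proper immersion $F:\Sigma\to\Omega$. Its area measure and energy measure are
\[
\mu_\Sigma=F_\#\HH^m,\qquad \nu_\Sigma=F_\#(|A|^2\HH^m).
\]
A \emph{modification} of $\Sigma$ in a ball $B$ is a submanifold which is isomorphic to $\Sigma$ over the complement of a compact subset of $B$. We call $\Sigma$ \emph{$\delta$-minimizing} if $\nu_\Sigma(B)\le\nu_{\Sigma'}(B)+\delta$ for all modifications $\Sigma'$ in balls $B\Subset\Omega$. Finally, $(V,\nu)$ is a \emph{minimizing pair} in $\Omega$ if there are $\delta_j$-minimizing submanifolds $\Sigma_j$, with $\delta_j\to0$, such that $\Sigma_j\to V$ as oriented varifolds and $\nu_{\Sigma_j}\to\nu$ as Radon measures.

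\begin{theorem}\label{thm:eps}
For every $\Lambda<\infty$ there is $\eps=\eps(m,n,\Lambda)>0$ with the following property. Let $(V,\nu)$ be a minimizing pair in $B_r(x)$ with
\[
\|V\|(B_r(x))\le\Lambda r^m,\qquad \nu(B_r(x))\le\eps r^{m-2}.
\]
Then near each point of $B_{r/2}(x)$ the varifold $V$ is a finite, possibly empty, sum of oriented real analytic graphs. Each graph is a critical point of $\mathcal E$, and $\nu$ is the sum of their energy measures.
\end{theorem}

Some comments are in order. First, the area ratio $\Lambda$ is arbitrary. The graphs may cross, touch or coincide, and each of them is single-valued. Second, the bound $m-2$ on the singular set holds for all minimizing pairs, and in that generality it is optimal for every $m\ge2$; see Section \ref{sec:7}. It therefore applies equally when the conormal along $\gamma$ is prescribed. Third, the results concern the interior, away from $\gamma$ and from the obstacle. They also concern the infimum over immersions. The varifold class in \cite[Theorem 1.2]{KZ} is larger, since it admits branching at no cost. We do not claim that its infimum is the same, or that all of its minimizers are regular.

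We recall the results closest to ours. Hutchinson \cite{Hu1} introduced curvature varifolds in order to minimize curvature integrals. The existence theory was extended to varifolds with boundary by Mantegazza \cite{Man} and Kuwert--Zhang \cite{KZ}, and to Riemannian manifolds by Mondino \cite{Mon}. For surfaces there is a well developed regularity theory, beginning with Simon \cite{Si93}; see \cite{Ri,KMS} for closed surfaces and \cite{Sch,DPR} for boundary value problems. The main content of our theorems is therefore the case $m\ge3$.

In that range, an integral varifold with $A\in L^p$ and $p>m$ is locally a union of multiple-valued $C^{1,\alpha}$ graphs, by Hutchinson \cite{Hu2} and Aiex \cite{Ai}. Mondino \cite[Remark 1.4]{Mon} asks about further regularity of minimizers, and points to the work of Moser \cite{Mos}, who obtained smoothness for minimizers of $\mathcal E$ in the case of Lipschitz graphs of codimension one. Lan \cite{Lan} proves analyticity of weak immersions which are critical for higher order, scale-invariant energies in even dimensions. In all of these results either the exponent is at least critical or a graph structure is assumed. We know of no earlier regularity theorem for $\mathcal E$ in dimension $m\ge3$ without such an assumption. Theorem \ref{thm:eps} is a counterpart of the theorem of Schoen--Uhlenbeck \cite{SU} for harmonic maps, and more closely of Lin's analysis of minimizing sequences of continuous maps \cite{Lin}.

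Following Simon \cite{Si93}, we work on the minimizing sequence and compare it with graphs. In dimension two the comparison surfaces are attached along circles which avoid the regions of concentrated curvature. In high dimensions these regions may cross every sphere and connect different sheets. They have to be removed by a surgery which produces a smooth immersion and whose cost is \emph{linear} in the energy of a thin shell. This is Proposition \ref{prop:replace}, the key result of the paper. Its proof has three parts.
\begin{enumerate}[(1)]
\item A submanifold of small energy splits into sheets of multiplicity one, up to cuts of small measure. Monodromy is ruled out on two-dimensional slices.
\item The regions of concentrated curvature are detached from the sheets. For this we add small closed submanifolds and exchange pieces with them. The resulting branch sets are resolved by Enneper's surface.
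\item The detached part misses a generic skeleton of codimension $m-2$. It can then be squeezed towards a set of dimension $m-3$, where its energy tends to zero.
\end{enumerate}

\medskip
\noindent\emph{Organization of the paper.} Section \ref{sec:2} contains notation and three consequences of varifold compactness. The sheets are found in Section \ref{sec:3} and smoothed in Section \ref{sec:4}. The surgery is carried out in Section \ref{sec:5}. We prove Theorem \ref{thm:eps} in Section \ref{sec:6} and Theorem \ref{thm:main} in Section \ref{sec:7}. The appendix treats higher regularity of graphs.

\section{Preliminaries}\label{sec:2}

\subsection{Notation}
We put $k=n-m$ and $B_r=B_r(0)$, and write $cB$ for the concentric dilate of a ball $B$. Let $\Sigma$ be a submanifold, with $\mu=\mu_\Sigma$ and $\nu=\nu_\Sigma$. For $X\subset\Sigma$ and $W\subset\R^n$ let $X|_W=X\cap F^{-1}(W)$. We denote by $|X|$ the unoriented varifold induced by $X$, by $\mu_X$ its weight, and by $\per(X;W)$ the perimeter of $X$ in the subset $\Sigma|_W$ of the Riemannian manifold $\Sigma$. We use the scale-invariant quantities
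\[
\theta_X(x,r)=\frac{\mu_X(B_r(x))}{\omega_mr^m},\qquad
p_X(x,r)=\frac{\per(X;B_r(x))}{r^{m-1}},\qquad
e(x,r)=\frac{\nu(B_r(x))}{r^{m-2}},
\]
and $\theta=\theta_\Sigma$. For a minimizing pair, $\theta$ and $e$ are defined using $\|V\|$ and $\nu$.

Let $T(y)$ be the \emph{affine} tangent plane at $y\in\Sigma$. Given a ball $B=B_r(x)$, we describe an oriented affine plane by its unit $m$-vector and by the normal component of $(z-x)/r$, where $z$ is any point of the plane. The Euclidean distance in these coordinates is denoted by $d_B$. On $\Sigma|_{cB}$ the coordinates of $T$ have gradient at most $C(c)|A|$.

For Lipschitz $f\ge0$ on $\Sigma$ and $s<r$, the monotonicity formula \cite[Sections 17, 18]{Si83} gives
\begin{equation}\label{eq:mono}
s^{-m}\int_{\Sigma|_{B_s(x)}}f\le r^{-m}\int_{\Sigma|_{B_r(x)}}f+\int_s^r\rho^{-m}\int_{\Sigma|_{B_\rho(x)}}(|\nabla f|+f|H|)\,d\rho .
\end{equation}
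Its differential form with $f=1$, together with the Cauchy--Schwarz inequality, yields
\begin{equation}\label{eq:mono2}
\sqrt{\theta(x,s)}\le\sqrt{\theta(x,r)}+C\int_s^r\sqrt{e(x,\rho)}\,\frac{d\rho}{\rho}.
\end{equation}
This inequality passes to the limit, so it also holds for minimizing pairs.

\subsection{Subsets with small perimeter and small curvature}
The first lemma is a form of the structure theorem for varifolds with zero curvature; see \cite{Hu2,Ai} and \cite[Section 4]{KZ}.

\begin{lemma}\label{lem:flat}
Let $\Sigma_i$ be submanifolds of a ball $B$ and let $X_i\subset\Sigma_i$. Suppose that the measures $\mu_{X_i}$ are locally bounded and that $\nu_{\Sigma_i}(B)+\per(X_i;B)\to0$. Then a subsequence of $|X_i|$ converges in $B$ to a locally finite sum of affine planes with integer multiplicities.
\end{lemma}

\begin{proof}
The first variations tend to zero locally, so a subsequence has an integral limit $V$ by Allard's compactness theorem \cite{All}. Apply the divergence theorem on $X_i$ to fields $\phi(T)\,Y\circ F$. In the limit, $\phi(T)V$ is stationary for every smooth $\phi\ge0$. Disintegrate $V$ with respect to $T$. By the constancy theorem almost every conditional measure is a multiple of $\HH^m$ on its plane. Since $V$ is rectifiable, only countably many planes occur. Their multiplicities are integers, and the mass bound gives local finiteness.
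\end{proof}

\begin{lemma}\label{lem:prop}
For each integer $q\ge0$ there is $\delta>0$ with the following property. If $\theta_X(x,1)\le q+\frac12$, and $e(x,\rho),\,p_X(x,\rho)\le\delta$ for all $\rho\in[r,1]$, where $r\le\frac12$, then $\theta_X(x,r)\le q+\frac12$.
\end{lemma}

\begin{proof}
By scaling and iteration we may assume $r\in[\frac14,\frac12]$. If the claim fails, Lemma \ref{lem:flat} gives a sum of planes with $\theta(x,r)\ge q+\frac12\ge\theta(x,1)$. The area ratio of a sum of planes is nondecreasing. It is constant on $[r,1]$ only if all the planes contain $x$, and in that case it is an integer. This is a contradiction.
\end{proof}

For $B=B_r(x)$ put $e_B=e(x,40mr)$. It will be important that the bound in (a) below involves only the energy, and not the perimeter of $S$.

\begin{lemma}\label{lem:plane}
For $0<\eta<\omega_m/4$ there are $\delta>0$ and $C<\infty$ as follows. Let $B=B_r(x)$ and $S\subset\Sigma$ satisfy
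\[
\theta_S(x,40mr)\le\tfrac32,\qquad p_S(x,40mr)\le\delta,\qquad e_B\le\delta,\qquad \mu_S(3B)\ge\omega_mr^m.
\]
Then there is $y_0\in S|_{3B}$ such that the oriented plane $L=T(y_0)$ satisfies
\begin{enumerate}[(a)]
\item $d_B(T(y),L)\le C\sqrt{e_B}$ for all $y\in S|_{20B}$ outside a set of volume $\eta r^m$;
\item $|\mu_S(B')-\HH^m(L\cap B')|\le\eta r^m$ for every ball $B'\subset20B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B=B_1$. In a sum of planes with $\theta(0,40m)\le\frac32$, at most one plane, counted with multiplicity, meets $\overline{B_{20}}$. Given $\eta'>0$, Lemma \ref{lem:flat} therefore provides $\delta'>0$ such that the following holds when $\delta\le\delta'$: if $X\subset S$ and $\per(X;B_{40m})\le(1+(40m)^{m-1})\delta'$, then $X$ or $S\setminus X$ has volume less than $\eta'$ over $B_{20}$.

Let $g$ be a coordinate of $T$, with median $g_0$ on $S|_{B_{20}}$. The integral of $|\nabla g|$ over $S|_{B_{40m}}$ is at most $C\sqrt{e_B}$. By the coarea formula, for any $\Delta>C\sqrt{e_B}/\delta'$ there is $t\in(g_0,g_0+\Delta)$ such that $X=S\cap\{g>t\}$ satisfies the above perimeter bound. As $X$ fills at most half of $S|_{B_{20}}$, it is the part of volume less than $\eta'$. Do the same for $-g$ and for all coordinates. For $\eta'$ small, and $y_0$ outside the exceptional sets, this gives (a).

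Now keep $\delta'$ fixed and let $\delta\to0$. Any limit of $|S|$ is a single plane near $\overline{B_{20}}$, and by (a) this plane is the limit of $L$. This proves (b).
\end{proof}

\section{Decomposition into sheets}\label{sec:3}

\subsection{Surfaces of small total curvature}
The next lemma excludes branching. Its proof starts with an argument of Chern--Lashof type \cite{CL}.

\begin{lemma}\label{lem:2d}
There is $c=c(n)>0$ as follows. Let $M$ be an oriented surface, properly immersed in $B_4$ by $F$, with $\int_M|A|^2\le c$. Let $\Gamma\subset M|_{B_2}$ be a piecewise smooth simple closed curve without cusps, and let $\pi:\R^n\to\R^2$ be linear. Suppose that along $\Gamma$ the tangent planes of $M$ lie in a ball of radius at most $1/10$ in the oriented Grassmannian, and that $\pi$ is injective on all planes in this ball. Then $\pi F(\Gamma)$ has rotation index $\pm1$.
\end{lemma}

\begin{proof}
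Consider the normal vectors $\xi$ with $|\xi|\le3$ and $|\xi||A|\ge1$. On this set the normal exponential map has Jacobian at most $(1+|\xi||A|)^2\le36|A|^2$. For small $c$ its image therefore misses some $a\in B_1$. On $\{|F-a|<3\}$ all critical points of $|F-a|^2$ are then nondegenerate minima. Hence the components of this set are discs, and $\Gamma$ bounds a disc $\Delta\subset M$.

The rotation index of $\Gamma$ with respect to a trivialization of $T\Delta$ is $\pm1$. Its index with respect to the framing defined by $\pi$ differs from this by the relative Euler number of $T\Delta$. Choose a metric connection on the tautological bundle which is flat on the given ball. By homogeneity its curvature can be bounded in terms of $n$. The parallel framing on the ball is homotopic to that of $\pi$, up to a reflection. The relative Euler number is thus bounded by $C\int_\Delta|A|^2$, so it vanishes for small $c$.
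\end{proof}

\subsection{Existence of sheets}
In the next proof the sheets are labelled by a majority vote, in the manner of the self-correction argument of \cite{BLR}.

\begin{proposition}\label{prop:sheets}
Let $\Sigma_i$ be submanifolds of $B_5$ with $\nu_{\Sigma_i}(B_5)\to0$, converging as varifolds to a sum of planes. Let $L_1,\dots,L_Q$ be those planes which meet $B_1$, repeated according to multiplicity. Then there are disjoint sets $S^1_i,\dots,S^Q_i\subset\Sigma_i$ such that $\per(S_i^a;B_1)\to0$ and $|S_i^a|\to|L_a|$ in $B_1$.
\end{proposition}

\begin{proof}
We omit the index $i$, and affine planes are unoriented. Constants may depend on the limit. Let $\mathcal L$ be the finite set of limit planes meeting $\overline{B_{9/2}}$.

\emph{Step 1. A covering map.}
Among the linear maps $\pi:\R^n\to\R^m$ with $\pi\pi^*=I$, fix a small ball $\mathcal P$ on whose closure $\pi$ is injective on each plane of $\mathcal L$. For any $m$-plane $P$, the integral of $|\det\pi|_P|^{-1/2}$ over all $\pi$ is finite and independent of $P$. So we can choose $\pi=\pi_i\in\mathcal P$ such that
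\[
\tilde\nu=(\pi F)_\#\big(|A|^2\,|\det\pi|_T|^{-1/2}\,\HH^m\big)
\]
has mass $o(1)$. Fix $\delta>0$, small in terms of $\mathcal L$ and $\mathcal P$, and define the compact set
\[
O=\pi F\big(\{y\in\Sigma|_{\overline{B_4}}:\dist(T(y),\mathcal L)\ge\delta\}\big).
\]
Let $y$ be one of the points in this formula. Apply \eqref{eq:mono} at $F(y)$, with $s\to0$, $r=\frac12$ and $f=\phi(T)$, where $\phi$ vanishes on $\mathcal L$ and equals $1$ at distance at least $\delta$ from $\mathcal L$. The left side is at least $\omega_m$, and the first term on the right is $o(1)$. By \eqref{eq:mono2} and the Cauchy--Schwarz inequality, there must be $\rho\le\frac12$ with $\nu(B_\rho(F(y)))>c\rho^{m-3/2}$, for a fixed $c>0$. Vitali's lemma now covers $O$ by balls $B_{\rho_j}(x_j)\subset\R^m$ with $\sum_j\rho_j^{m-3/2}=o(1)$.

Fix $L\in\mathcal L$ meeting $B_1$, with multiplicity $q$. Put $D=\pi(L\cap B_{3/2})$ and
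\[
\Sigma^L=\{y\in\Sigma|_{B_4}:\dist(T(y),L)<\delta,\ \pi F(y)\in D\}\subset\Sigma|_{B_2}.
\]
These sets are disjoint for different $L$. The map $\pi F:\Sigma^L\to D$ is a local diffeomorphism, and it is proper over $D\setminus O$. Its number of preimages tends to $q$ in $L^1(D)$. Indeed, count preimages with a weight $\phi(T)$ which is $1$ near $L$ and is supported in the $\delta$-neighborhood of $L$. This changes the count by $o(1)$ in $L^1$. The weighted count has mean $q+o(1)$ and total variation at most $C\int|A|=o(1)$, so the Poincar\'e inequality applies.

\emph{Step 2. Most triangles have trivial monodromy.}
Call a triangle with vertices in $D$ \emph{admissible} if its boundary misses $O$ and all lifts of its boundary to $\Sigma^L$ are closed. Put $\mathfrak m=\tilde\nu+\sum_j\rho_j^{m-3/2}\delta_{x_j}$. For $x\in D\setminus O$ and independent uniform points $b,b'\in D$, we claim that
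\begin{equation}\label{eq:triangle}
\mathbb P\big((x,b,b')\text{ is not admissible}\big)\le C\int|z-x|^{3/2-m}\,d\mathfrak m(z)+o(1).
\end{equation}
The segment $[x,b]$ meets $B_{\rho_j}(x_j)$ with probability at most $C\min\{1,\rho_j/|x-x_j|\}^{m-1}$. Averaging over $x$ treats $[b,b']$. So the probability of meeting $O$ obeys \eqref{eq:triangle}.

Let $W$ be the span of $b-x$ and $b'-x$. Its law has bounded density on the Grassmannian. Consider the slice $M=(\pi F)^{-1}(x+W)\subset\Sigma|_{B_4}$. For $m=2$ it has energy $o(1)$. Let $m\ge3$. Since $x$ is a regular value of $\pi F$, the slice is transversal for almost every $W$. Let $J$ and $\sigma$ be the Jacobian and the least singular value of the map $P_{W^\perp}\pi:T_y\Sigma\to W^\perp$. Then $|A_M|\le C|A|/\sigma$ and $J\le\sigma$. The coarea formula gives
\[
\int\!\!\int_M|A_M|^2\,d\HH^2\,dW\le C\int_\Sigma\frac{|A|^2}{|\pi F-x|^{m-2}}\int_{\{W\ni\,\pi F-x\}}\frac{dW}{\sigma}\,d\HH^m .
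\]
Let $s_m\le s_{m-1}$ be the two least singular values of $\pi|_T$, and let $v\in\R^m$ be a unit singular vector for $s_m$. Then
\[
\sigma\ge\max\{s_m,\,s_{m-1}|P_Wv|\}\ge|\det\pi|_T|^{1/2}\,|P_Wv|^{1/2}.
\]
The average of $|P_Wv|^{-1/2}$ over the $2$-planes containing a given line is bounded. Hence the expected energy of $M$ is at most $C\int|z-x|^{2-m}d\tilde\nu$. The probability that $M$ violates the energy bound of Lemma \ref{lem:2d} thus obeys \eqref{eq:triangle} as well.

Suppose that neither event occurs. A cycle of length $l$ of the monodromy gives a simple closed curve in $M$ which projects to the $l$-fold boundary of the triangle. Along it the tangent planes of $M$ are $C\delta$-close to a fixed plane. Lemma \ref{lem:2d} gives $l=1$, and \eqref{eq:triangle} follows.

\emph{Step 3. Labels.}
Let $\eta=\mathfrak m(\R^m)^{1/2}$. The points $x$ with $\mathfrak m(B_r(x))>\eta r^{m-1}$ for some $r$ are covered by open balls whose radii satisfy $\sum r^{m-1}\le C\eta$. Let $X$ be the complement of these balls in $D$. Then $D\setminus X$ has measure and relative perimeter $o(1)$. On $X$ the integral in \eqref{eq:triangle} is at most $C\eta$. In particular $X\cap O=\emptyset$, and the probability in \eqref{eq:triangle} is less than $1/10$ on $X$.

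Fix $b_0\in X$ with $q$ preimages. Denote by $\tau_{xb}$ the bijection from the fibre over $x$ to the fibre over $b$ given by lifting $[x,b]$, when this segment misses $O$. For $x\in X$ we have $\tau_{bb_0}\tau_{xb}=\tau_{b'b_0}\tau_{xb'}$ with probability at least $4/5$. Consequently $\tau_{bb_0}\tau_{xb}$ takes one value $\ell_x$ with probability greater than $1/2$.

The set of $x\in D\setminus O$ having such a majority value is open, and $\ell_x$ is continuous on it. Indeed, if $[x,b]$ misses $O$, then so does the solid triangle $(x,x',b)$ for $x'$ near $x$, and Fatou's lemma applies. We obtain $q$ disjoint smooth sections of $\Sigma^L$ over a neighborhood of $X$. The images of $X$ under these sections have perimeter $o(1)$ over $B_1$, and each of them converges to $|L|$.
\end{proof}

\subsection{Decay of the perimeter}
To follow a sheet through many scales we shall let it minimize perimeter, up to a volume term.

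\begin{lemma}\label{lem:per}
Given $\Lambda$, for all sufficiently small $\delta>0$ there is $\eps>0$ as follows. Suppose that $\theta(x,r)\le\Lambda$, $e(x,r)\le\eps$, and that
\[
\per(X;B_r(x))\le\per(X';B_r(x))+\frac\eps r\vol(X\triangle X')
\]
whenever $X\triangle X'$ lies over a compact subset of $B_r(x)$. If $p_X(x,r)\le\delta$, then $p_X(x,r/10)\le\delta$.
\end{lemma}

\begin{proof}
Let $B_r(x)=B_5$. Fix $\delta$ and take a sequence of counterexamples $X_i\subset\Sigma_i$ with $\eps\to0$. After passing to a subsequence, Proposition \ref{prop:sheets} gives sheets $S_i^a$. By Allard's compactness theorem, $|X_i\cap S_i^a|$ subconverges in $B_1$ to the varifold of a set $Y_a\subset L_a$ of relative perimeter at most $C\delta$. By the isoperimetric inequality in the disc $L_a\cap B_1$, either $Y_a$ or its complement has measure at most $C\delta^{m/(m-1)}$.

Let $X_i'$ be the union of those $S_i^a$ for which the complement is the small set. Over $B_1$, the volume of $X_i\triangle X_i'$ is at most $C(\Lambda)\delta^{m/(m-1)}+o(1)$. Replace $X_i$ by $X_i'$ over $B_\rho$, where $\rho\in(\frac12,1)$ is chosen by the coarea formula. This gives $\per(X_i;B_{1/2})\le C(\Lambda)\delta^{m/(m-1)}+o(1)$, a contradiction for small $\delta$.
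\end{proof}

\section{Smoothing the sheets}\label{sec:4}

\subsection{Almost flat submanifolds}\label{sec:setup}
Fix planes $L_1,\dots,L_Q$ through the origin, not necessarily distinct, with $Q\ge0$. We choose constants in the following order. Put
\[
\kappa=10^{-4}/m,\qquad \eta_0=10^{-2}\omega_m(\kappa/40)^m.
\]
Next, $\delta_0>0$ is small. In particular $(Q+1)\delta_0$ is admissible in Lemma \ref{lem:prop} for $q=0,1,Q$, and in Lemma \ref{lem:plane} for $\eta=\eta_0$. Then $\eps_0\ll\delta_0$. Last, we choose $\eps_1\ll\eps_0$ and a small open neighborhood $\mathcal U$ of $\sum_a|L_a|$ among the varifolds in $B_{20}$. A submanifold $\Sigma$ of $B_{20}$ is called \emph{almost flat} if $|\Sigma|\in\mathcal U$ and $\nu(B_{20})\le\eps_1$. In this section $\Sigma$ is almost flat, and the constants $C$ depend only on $n$ and $Q$.

For $\beta\in\{m-2,m-1\}$, a ball $B_\rho(x)$ with $x\in B_3$ and $\rho\le1$ is called \emph{$\beta$-bad} if $\nu(B_\rho(x))>\eps_0\rho^\beta$. Every $(m-2)$-bad ball is $(m-1)$-bad. Let $\rho_*$ be the supremum of the radii of the $(m-1)$-bad balls. Then $\rho_*^{m-1}\le\eps_1/\eps_0$, so $\rho_*$ is as small as we wish. Define the $\kappa$-Lipschitz functions
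\[
h_\beta(z)=\sup\big\{(2\rho-\kappa|z-x|)_+ : B_\rho(x)\text{ is $\beta$-bad}\big\}.
\]
Empty suprema are zero. We have $h_{m-2}\le h_{m-1}\le2\rho_*$ and
\begin{equation}\label{eq:notbad}
\nu(B_\rho(z))\le\eps_0\rho^\beta\qquad\text{if }z\in B_3\text{ and }h_\beta(z)\le\rho\le1.
\end{equation}
We call $B_r(x)$ \emph{good} if $x\in B_3$ and $h_{m-2}(x)\le r\le\frac12$.

The closure of $\{h_\beta>0\}$ is covered by finitely many balls $B^i=B_{r_i}(x_i)$ such that
\begin{equation}\label{eq:cover}
\text{the balls }\tfrac16B^i\text{ are disjoint},\qquad \tfrac{\kappa}{12}B^i\text{ is $\beta$-bad},\qquad h_\beta(x_i)\le\kappa r_i.
\end{equation}
To see this, apply Vitali's lemma to the $(2/\kappa)$-fold dilates of the bad balls, and dilate the selected balls by $6$. There are finitely many, since the smoothness of $\Sigma$ bounds the bad radii from below. Then discard each ball which is contained in another one. If $h_\beta(x_i)>\kappa r_i$, then $\overline{B^i}$ lies in the $(2/\kappa)$-fold dilate of a bad ball, so $B^i$ has been discarded. We denote by $U$ the union of the covering balls for $\beta=m-1$.

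\begin{lemma}\label{lem:labels}
There are sets $S_1,\dots,S_Q\subset\Sigma|_{B_4}$, with $|S_a|$ as close to $|L_a|$ as we wish, such that
\[
\theta(x,r)\le Q+\tfrac12,\qquad\theta_{S_a}(x,r)\le\tfrac32,\qquad p_{S_a}(x,r)\le\delta_0
\]
for every good ball $B_r(x)$. Over a neighborhood of $B_3\cap\{h_{m-2}=0\}$, the sets $S_a$ form a partition of $\Sigma$ into open and closed sets, and $F$ embeds each of them.
\end{lemma}

\begin{proof}
Let $S^a$ be the sheets in $B_4$ given by Proposition \ref{prop:sheets}. Choose $S_a$ minimizing
\[
\per(S;B_4)+\eps_0\vol(S\triangle S^a)
\]
among subsets of $\Sigma|_{B_4}$. The minimum is at most $\per(S^a;B_4)$, which is arbitrarily small compared with $\eps_0$. Hence $S_a$ has small perimeter and $|S_a|$ is close to $|L_a|$.

Let $B_r(x)$ be good. Lemma \ref{lem:prop} bounds $\theta$ on the concentric balls of radius at least $r$. Iterating Lemma \ref{lem:per}, starting from radius $1$, gives $p_{S_a}(x,\rho)\le\delta_0$ for $\rho\in[r,1]$. By Lemma \ref{lem:prop} again, the area ratio in $B_r(x)$ is at most $\frac32$ for $S_a$, and at most $\frac12$ for $S_a\cap S_b$, $a\ne b$, and for $\Sigma\setminus\bigcup_aS_a$.

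If $h_{m-2}(x)=0$, these bounds hold for all small $r$. Almost minimizers of perimeter have perimeter density at least $c(m)>\delta_0$ at every boundary point \cite[Chapter 21]{Mag}. So no point of $F^{-1}(x)$ is on the boundary of $S_a$. Near $x$, each $S_a$ is therefore a union of local branches of $\Sigma$ through $x$, up to a null set. Letting $r\to0$ shows that $S_a$ contains at most one branch, and that each branch belongs to exactly one $S_a$.
\end{proof}

\subsection{Smoothing at a variable scale}
A \emph{scale function} is a $\kappa$-Lipschitz function $h$ with $h_{m-2}\le h\le\kappa$. The construction below is of Reifenberg type \cite{Rei}; planes are glued by taking a zero set, much as in \cite{FMN}. We say that an immersed manifold \emph{contains a copy} of an embedded oriented manifold $O$ if some open subset is mapped onto $O$ by an orientation-preserving diffeomorphism.

\begin{proposition}\label{prop:smooth}
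Fix $a$, and let $\tau>0$ be sufficiently small, depending on $\Sigma$. To each scale function $h$ one can assign an embedded submanifold $G=G_a(h)$ of $B_2$ with the following properties, where $\hat h=\max\{h,\tau\}$.
\begin{enumerate}[(1)]
\item In $\{h<\tau\}$ we have $G=F(S_a)$, with the same orientation. Near a point $z$, the submanifold $G$ depends only on the values of $h$ in $B_{10\hat h(z)}(z)$.
\item For $W\subset B_2$ and $W^+=\bigcup_{z\in W}B_{200m\hat h(z)}(z)$,
\[
\mu_G(W)\le C\mu(W^+),\qquad\nu_G(W)\le C\nu(W^+)+o(1)\quad\text{as }\tau\to0,
\]
uniformly in $h$ and $W$.
\item The normal bundle of $G$ is trivial.
\item Let $x\in B_{3/2}$, $\rho\le\kappa/10$ and $\hat h(x)\le\kappa\rho$. There is a closed oriented manifold, immersed in $B_{10\rho}(x)$, which contains a copy of $G\cap B_\rho(x)$ and has area at most $C\rho^m$ and energy at most $C\rho^{m-2}$.
\item Over $L_a\cap B_{3/2}$, the submanifold $G_a(h_{m-1})$ is the graph of a function $u_a$ with $|u_a|+|Du_a|\le1/10$. Moreover $\mu(U)+\mu_{G_a(h_{m-1})}(U)\le C\rho_*$.
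\end{enumerate}
\end{proposition}

\begin{proof}
Write $S=S_a$. A \emph{lattice ball} is a good ball $B=B_r(x)$ with $r\in2^{\Z}$, $r\le4\kappa$ and $x\in B_{5/2}\cap\frac{r}{10\sqrt n}\Z^n$. Call it \emph{occupied} if $\mu_S(3B)\ge\omega_mr^m$. For each occupied ball fix a plane $L_B$ as in Lemma \ref{lem:plane}. Let $N_B$ be the projection onto its normal space, and let $\ell_B(z)=N_B(z-z_B)$ with $z_B\in L_B$.

If $B'$ is also occupied, has radius at least $\kappa r/40$, and satisfies $3B'\subset20B$, then
\begin{equation}\label{eq:neighbor}
d_B(L_B,L_{B'})\le C(\sqrt{e_B}+\sqrt{e_{B'}})\le C\sqrt{\eps_0}.
\end{equation}
Indeed, by the choice of $\eta_0$, some point of $S|_{3B'}$ lies outside both exceptional sets in Lemma \ref{lem:plane}(a).

\emph{Construction.}
For occupied $B$ with $r>10\tau$ put $f_B=\ell_B$. If $r\le10\tau$, then $B$ is close to $\{h_{m-2}=0\}$. By Lemma \ref{lem:labels}, $F(S)\cap20B$ is then a nearly flat graph over $L_B$. In this case let $f_B$ be $\ell_B$ minus the graph function, so that $f_B$ vanishes on $F(S)$. After rescaling $B$ to unit size, the $C^2$ norm of $f_B-\ell_B$ is at most $Cr\sup|A|$, with the supremum taken over this graph. By uniform continuity of $A$, this is at most $C\sqrt{e_B}+o(\tau)$.

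Let $\mathcal B(h)$ consist of the lattice balls $B_r(x)$ with $\hat h(x)\le r\le4\hat h(x)$. The balls $\frac1{10}B$, $B\in\mathcal B(h)$, cover $\overline{B_2}$. Intersecting members have radii within a factor $4$, and the balls $40mB$ have bounded overlap. Normalizing fixed bump functions gives a partition of unity $\phi_B$ subordinate to $\mathcal B(h)$, with $|D^j\phi_B|\le Cr^{-j}$ for $j\le2$.

For occupied $B\in\mathcal B(h)$ let $\mathcal T_B=\{z\in\overline B:\dist(z,L_B)\le r/100\}$. By Lemma \ref{lem:plane}(b), every member of $\mathcal B(h)$ whose closure meets $\mathcal T_B$ is occupied. Near $\mathcal T=\bigcup\mathcal T_B$ we may thus define $f=\sum\phi_Bf_B$, and let $\Pi$ be the spectral projection belonging to the $k$ largest eigenvalues of $\sum\phi_BN_B$. Put
\[
G=\{z\in\mathcal T\cap B_2:\Pi(z)f(z)=0\}.
\]
On $\mathcal T_B$ the equation is equivalent to $N_B\Pi f=0$. By \eqref{eq:neighbor}, the rescaled $C^2$ norm of $N_B\Pi f-\ell_B$ is at most
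\[
\alpha_B=C\max\{\sqrt{e_{B'}}:B'\in\mathcal B(h),\ \overline{B'}\cap\overline B\ne\emptyset\}+o(\tau)\le C\sqrt{\eps_0}.
\]
Hence $G\cap\mathcal T_B$ is a graph over part of $L_B$, with rescaled $C^2$ norm at most $C\alpha_B$. Each $z\in G$ lies in $\frac1{10}B'$ for some $B'\in\mathcal B(h)$, and then in the interior of $\mathcal T_{B'}$ by \eqref{eq:neighbor}. So $G$ is a relatively closed submanifold without boundary. The planes $L_B$ orient it consistently.

\emph{Proof of (1) and (2).}
The dependence on $h$ is local by construction. In $\{h<\tau\}$ all the maps $f_B$ involved vanish on the graph $F(S)$, so this graph is $G$. This proves (1). The piece $G\cap\mathcal T_B$ has area at most $Cr^m\le C\mu_S(3B)$ and energy at most $C\alpha_B^2r^{m-2}$. Summing, and using $r\ge\tau$, gives (2), with an error term of the form $o(1)\mu(W^+)$.

\emph{Passing to larger scales.}
Let $z\in G$, and let $B\ni z$ be a lattice ball of radius $r\ge\hat h(z)/2$. Then $B$ is occupied, and
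\begin{equation}\label{eq:chain}
\dist(z,L_B)\le C\sqrt{\eps_0}\,r,\qquad
\angle(T_zG,L_B)\le C\sum_{\substack{\rho\in2^\Z\\ \hat h(z)/2\le\rho\le r}}\sqrt{e(z,500m\rho)}+o(1).
\end{equation}
For $r$ comparable to $\hat h(z)$ this follows from the construction. When the radius is doubled, Lemma \ref{lem:plane}(b) shows that the new ball is occupied, and \eqref{eq:neighbor} compares the two planes. The errors in the distance form a geometric series, which proves \eqref{eq:chain}.

\emph{Proof of (3).}
By \eqref{eq:chain}, the projection $\Pi_\lambda$ associated with the scale function $\max\{h,\lambda\}$ is defined along $G$ for $\tau\le\lambda\le\kappa$. It is close to the normal projection of $G$ for $\lambda=\tau$. For $\lambda=\kappa$ it is close to the constant normal projection of $L_a$, since $|S|$ is close to $|L_a|$. By \eqref{eq:neighbor}, $\Pi_\lambda$ and $\Pi_{\lambda'}$ are uniformly close if $\lambda\le\lambda'\le2\lambda$. Their ranges are therefore all isomorphic bundles.

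\emph{Proof of (4).}
We may assume that $G$ meets $B_\rho(x)$. Put
\[
h'(z)=\max\big\{h(z),\ \kappa\min\{\rho,(|z-x|-2\rho)_+\}\big\}.
\]
By (1), $G'=G_a(h')$ agrees with $G$ in $B_\rho(x)$. By (2), it has area at most $C\rho^m$ and energy at most $C\rho^{m-2}$ in $B_{6\rho}(x)$. Take a lattice ball $B\supset B_{7\rho}(x)$ of radius between $10\rho$ and $20\rho$. By \eqref{eq:chain} it is occupied, and $L_B$ meets $B_{2\rho}(x)$.

In the shell $3\rho\le|z-x|\le7\rho$ we have $\kappa\rho\le h'\le8\kappa\rho$. By \eqref{eq:neighbor}, all planes used for $G'$ in this shell are $C\sqrt{\eps_0}$-close to $L_B$. By Lemma \ref{lem:plane}(b), all balls of $\mathcal B(h')$ there which meet $L_B$ are occupied. So for $4\rho\le|z-x|\le6\rho$, the submanifold $G'$ is a single graph over $L_B$ with small rescaled $C^2$ norm. Cut off the graph function, and close up the resulting flat annulus by a fixed hypersurface of revolution in an $(m+1)$-plane containing $L_B$.

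\emph{Proof of (5).}
Let $h=h_{m-1}$. By \eqref{eq:notbad}, the sum in \eqref{eq:chain} is at most $C\sqrt{\eps_0}$. The planes $L_B$ of the largest lattice balls are close to $L_a$. Hence $G$ is close to $L_a$ in position and direction, and over $L_a\cap B_{3/2}$ it is a finite disjoint union of graphs. By \eqref{eq:cover}, Lemma \ref{lem:labels} and (2),
\[
\mu(U)+\mu_G(U)\le C\sum r_i^m\le C\rho_*\,\eps_1/\eps_0\le C\rho_* .
\]
Outside $U$ we have $G=F(S)$. Thus $|G|$ is close to $|L_a|$, and there is exactly one graph.
\end{proof}

\section{Surgery}\label{sec:5}

\subsection{Exchanging sheets}

\begin{lemma}\label{lem:swap}
Let $G$ be an embedded oriented $m$-manifold with trivial normal bundle, and let $N\subset G$ be a compact two-sided hypersurface with smooth boundary. Suppose that $\Sigma$ contains three disjoint copies of a neighborhood of $N$ in $G$. Cut them along $N$, and glue the negative side of each to the positive side of the next, cyclically. After a change in an arbitrarily small neighborhood of $\partial N$ in these copies, the result is a smooth oriented immersion. The energy increases by at most $C(n)\HH^{m-2}(\partial N)$, and the area increases arbitrarily little.
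\end{lemma}

\begin{proof}
Use the exponential map of $G$ and a unit normal field of $G$ to define tubular coordinates $\Xi(y,w,z)$, where $(y,w,z)\in\partial N\times\C\times\R$ and $G$ corresponds to $z=0$. Near $\partial N$ the reglued manifold is parametrized by $(y,\zeta)\mapsto\Xi(y,\zeta^3,0)$.

Enneper's surface $\zeta\mapsto(\zeta^3-3\bar\zeta,\,3\operatorname{Re}\zeta^2)$ is immersed. Cutting off its lower order terms at a large radius gives an immersion $E:\C\to\C\times\R$ which equals $(\zeta^3,0)$ outside a compact set. Replace the above parametrization by $\Xi(y,\lambda^3E(\zeta/\lambda))$. As $\lambda\to0$, the changed part converges after rescaling to the product of $E$ and $\R^{m-2}$, uniformly along $\partial N$. Its area tends to zero, and its energy tends to $\HH^{m-2}(\partial N)$ times the energy of $E$.
\end{proof}

\subsection{Squeezing a thin submanifold}
The next lemma is a deformation argument in the spirit of Federer--Fleming \cite{FF}. In order to control curvature we take preimages rather than images. The maps are modelled on the opening and shrinking constructions for Sobolev maps in \cite{BL,BPV}.

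\begin{lemma}\label{lem:squeeze}
Let $m\ge3$. There are $c,C>0$, depending only on $n$, as follows. Let $0<t<s/2$, and let $Z$ be a submanifold of $B_s$ of finite area and energy. Suppose that its image is covered by balls of radii $r_i$ with $\sum r_i^{m-2}\le ct^{m-2}$. Then for every $\eta>0$ there is a modification $Z'$ of $Z$ in $B_s$ such that
\[
\nu_{Z'}(B_s)\le C(\nu_Z+t^{-2}\mu_Z)(B_s\setminus B_{s-t})+\eta.
\]
\end{lemma}

\begin{proof}
Rescale so that $t$ is a large dimensional constant. Choose radial cutoff functions $\chi_0,\dots,\chi_{n+1}$, equal to $1$ inside and $0$ outside, with $|D\chi_i|\le2$ and $|D^2\chi_i|\le C$. We arrange that their transitions occur in shells of unit width in $B_s\setminus B_{s-t}$, ordered from the outside inwards, at distance at least $10n$ from each other and from the two boundary spheres. For $\delta\in(0,1)$ put $\lambda=1-(1-\delta)\chi_{n+1}$. All constants below are independent of $\delta$.

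\emph{Step 1. The map.}
Let $c_0=1/(10n)$. Let $\psi$ be the odd $C^2$ function with $\psi'(v)=\mathrm{const}\cdot(c_0^2-v^2)_+^{3/2}$ and $\psi(c_0)=\frac12$. Note that $(\psi')^{-1/2}$ is integrable on $(-c_0,c_0)$. With $j_i$ the integer nearest to $x_i$, define
\[
v_i=\frac{x_i-j_i}{\lambda(x)},\qquad\Psi_i(x)=(1-\chi_i)x_i+\chi_i\,(j_i+\psi(v_i)),\qquad i=1,\dots,n.
\]
The map $\Psi$ is $C^2$, and $|\Psi(x)-x|\le\sqrt n$, $|D\Psi|\le C/\lambda$, $|D^2\Psi|\le C/\lambda^2$.

Let $\Gamma$ be the set of points having at least $m-2$ coordinates in $\Z+\frac12$. This is a skeleton of dimension $k+2$. Let $\sigma_{k+1}(x)$ be the $(k+1)$-st largest singular value of $D\Psi(x)$. We claim that every unit cube $I$ satisfies
\begin{equation}\label{eq:weight}
\int_{I\setminus\Psi^{-1}(\Gamma)}\frac{dx}{\lambda^{k+3}\,\sigma_{k+1}}\le C\sup_I\lambda .
\end{equation}
At a given point, at most one of $\chi_1,\dots,\chi_n$ is in transition. Call any other index $i$ \emph{free} if $\chi_i=0$, \emph{active} if $\chi_i=1$ and $|v_i|<c_0$, and \emph{frozen} otherwise. If $\Psi(x)\notin\Gamma$, at most $m-3$ indices are frozen. So at least $k+2$ indices are free or active. The corresponding rows of $D\Psi$ are $e_i$ and $\psi'(v_i)(e_i-v_iD\lambda)/\lambda$, respectively. Their directions are uniformly independent, and free indices occur only where $\lambda=1$.

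Put $d_i=1$ for free indices and $d_i=\psi'(v_i)$ for active ones. Among any $k+2$ such indices discard one with the least $d_i$. The second least value is at least the geometric mean of the two least, and all $d_i$ are bounded. Hence
\[
\lambda\,\sigma_{k+1}\ge c\prod_{i\text{ active}}\psi'(v_i)^{1/2}.
\]
This proves \eqref{eq:weight} where $\lambda=1$. Where $\lambda<1$, all of $\chi_1,\dots,\chi_n$ equal $1$, so at least $k+3$ indices are active. Substitute $v_i$ for $x_i$ for all active $i$. For fixed $j_i$ this substitution is injective, and it contributes a factor at most $C\lambda^{k+3}$. This proves \eqref{eq:weight}.

\emph{Step 2. A random perturbation.}
Let $a,b_i,b_i'$ be independent and uniformly distributed in a small fixed ball about $0$ in $\R^n$. Consider the diffeomorphism
\[
\Theta(z)=z+\chi_0(z)\Big(a+\sum_{i=1}^n(b_i\sin z_i+b_i'\cos z_i)\Big)
\]
and put $\Phi=\Theta\circ\Psi$. This map sends $B_s$ to itself and is the identity near $\partial B_s$. Define
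\[
Z'=\{(x,y)\in B_s\times Z:\Phi(x)=F(y)\},
\]
mapped to $\R^n$ by $(x,y)\mapsto x$. Let $B'$ be the ball bounded by the inner edge of the transition shell of $\chi_0$. Outside $B'$ we have $\Phi=\Theta$, and the energy of $Z'$ there is at most $C(\nu_Z+\mu_Z)(B_s\setminus B_{s-t})$. On $B'$ we have $\Phi=\Phi_0+a$, with $\Phi_0$ independent of $a$.

For almost every $a$, the map $\Phi$ is transversal to $F$. This follows from Sard's theorem, applied on each of the strata cut out by the hypersurfaces $\{v_i=\pm c_0\}$, on which $\Phi_0$ is smooth. In that case $Z'$ is a proper oriented $C^2$ immersion.

The probability that $\Theta(\Gamma\cap B')$ meets a given ball of radius $r_i\le1$ is at most $Cr_i^{m-2}$. For small $c$ it follows that, with probability at least $1/2$, the immersion $Z'$ has no point over $B'\cap\Psi^{-1}(\Gamma)$.

\emph{Step 3. The expected energy.}
Let $P^\perp$ be the projection onto the normal space of $Z$ at $y$. Let $J$ and $\sigma$ be the $k$-dimensional Jacobian and the $k$-th singular value of $P^\perp D\Phi(x)$. Differentiating a local defining equation twice gives
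\[
|A_{Z'}|\le\frac C\sigma\big(|A||D\Phi|^2+|D^2\Phi|\big),\qquad\text{so}\qquad J|A_{Z'}|^2\le\frac{C(1+|A|^2)}{\lambda^{k+3}\sigma}.
\]
By the coarea formula, the integral with respect to $a$ of the energy of $Z'$ over $B'\setminus\Psi^{-1}(\Gamma)$ is at most
\[
C\int_Z(1+|A|^2)\int_{B'\cap B_{2\sqrt n}(F(y))\setminus\Psi^{-1}(\Gamma)}\frac{dx}{\lambda^{k+3}\sigma}\,d\HH^m(y).
\]
The image of the unit ball under $D\Psi(x)$ contains a disc of radius $\sigma_{k+1}(x)$ in some $(k+1)$-plane. On this plane $P^\perp D\Theta$ is a random $k\times(k+1)$ matrix with bounded density and bounded support. The matrices of rank less than $k$ have codimension two, so the inverse of its least singular value has bounded expectation. Therefore $\mathbb E[1/\sigma]\le C/\sigma_{k+1}(x)$. By \eqref{eq:weight}, the expected energy over $B'\setminus\Psi^{-1}(\Gamma)$ is at most
\[
C(\nu_Z+\mu_Z)(B_s\setminus B_{s-t})+C\delta\,(\nu_Z+\mu_Z)(B_s).
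\]
Choose $\delta$ small. Then choose parameters in the event of Step 2 for which this energy is at most four times its expectation. A final $C^2$ approximation makes $Z'$ smooth.
\end{proof}

\subsection{The comparison submanifold}
We return to the setting of Section \ref{sec:setup}. From now on constants may depend on $\eps_0$.

\begin{proposition}\label{prop:replace}
Let $\Sigma$ be almost flat and let $\eta>0$. There are smooth functions $u_a:L_a\cap B_{3/2}\to L_a^\perp$ with $|u_a|+|Du_a|\le1/10$ whose suitably oriented graphs $G_a$ have the following properties.
\begin{enumerate}[(i)]
\item Over a neighborhood of $B_{3/2}\setminus U$, the submanifold $\Sigma$ is the disjoint union of copies of the $G_a$. Moreover $\mu(U)+\sum_a\mu_{G_a}(U)\le C\rho_*$.
\item For every Borel set $W$, we have $\nu_{G_a}(W)\le C\nu(\{\dist(\cdot,W)<C\rho_*+\eta\})+\eta$.
\item Let $\frac34<s<1$ and $0<t<\frac1{20}$ satisfy $C(\rho_*+\eta)\le t$ and $C\nu(U)\le t^{m-2}$. Then $\Sigma$ has a modification $\Sigma'$ in $B_{s+t}$ which over $B_{s-t}$ is the disjoint union of copies of the $G_a$ and of a submanifold $Z'$, and
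\[
\nu_{Z'}(B_{s-t})+\nu_{\Sigma'}(B_{s+t}\setminus B_{s-t})\le C\nu(B_{s+2t}\setminus B_{s-2t})+\eta.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $G_a$ be the graph in Proposition \ref{prop:smooth}(5), with $\tau$ small. Then (i) and (ii) follow from that proposition and Lemma \ref{lem:labels}.

For (iii), let $B^1,\dots,B^I$ be those balls of \eqref{eq:cover}, for $\beta=m-2$, which meet $\overline{B_{s+t/2}}$. We order them so that $r_1\ge r_2\ge\dots$, and we may assume $r_1\le t/1000$. If $m=2$ there are no such balls, and only Step 3 below is needed. Write $\sum'$ for a sum over the indices such that $40B^i$ meets the shell $B_{s+t}\setminus B_{s-t}$, and put $\Delta=\nu(B_{s+2t}\setminus B_{s-2t})$. By \eqref{eq:cover},
\begin{equation}\label{eq:content}
\sum r_i^{m-2}\le C\nu(U),\qquad {\sum}'r_i^{m-2}\le C\Delta .
\end{equation}
In Steps 1 and 2 we fix $a$ and write $G=G_a(h_{m-2})$. By Proposition \ref{prop:smooth}(2), $\mu_G(3B^i)\le Cr_i^m$.

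\emph{Step 1. A closed manifold containing the new part of $G$.}
Let $\tilde B^i$ be concentric with $B^i$, with independent radii uniformly distributed in $[2r_i,3r_i]$. Almost surely, the spheres $\partial\tilde B^i$ cut $G$ in smooth hypersurfaces which are pairwise transversal. Put
\[
b_i=\sum_{j<i}\HH^{m-2}(G\cap\partial\tilde B^i\cap\partial\tilde B^j).
\]
By the coarea formula the $j$-th term has expectation at most $Cr_i^{m-1}/r_j$. For each dyadic size of $r_j\ge r_i$, only boundedly many balls $3B^j$ meet $3B^i$. So $\mathbb E\,b_i\le Cr_i^{m-2}$, and we can fix radii with $\sum'b_i\le C\Delta$.

Let $D_i$ be the closed manifold which Proposition \ref{prop:smooth}(4) gives for the ball $4B^i$. We claim that for every compact $K\subset G\cap\bigcup_{j\le i}\tilde B^j$ there is a closed oriented immersed manifold containing a copy of a neighborhood of $K$ in $G$. It is made from two copies of each $D_j$, $j\le i$, by one application of Lemma \ref{lem:swap} in each $4B^j$, at a cost of at most $Cb_j$.

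We argue by induction on $i$. The open subset $G\cap\partial\tilde B^i\cap\bigcup_{j<i}\tilde B^j$ of $G\cap\partial\tilde B^i$ contains $K\cap\partial\tilde B^i$. Its boundary lies in finitely many smooth closed hypersurfaces of total measure $b_i$. Approximating it from inside, we find in it a smooth compact domain $N$ which contains $K\cap\partial\tilde B^i$ in its interior and satisfies $\HH^{m-2}(\partial N)\le Cb_i$. Apply the induction hypothesis to $(K\setminus\tilde B^i)\cup N$, and add two copies of $D_i$. There are now three copies of a neighborhood of $N$. Exchange them along $N$ by Lemma \ref{lem:swap}. The old copy outside $\tilde B^i$ is then continued across $N$ by a copy of $G\cap\tilde B^i$ from $D_i$. Since $\partial N\cap K=\emptyset$, this proves the claim.

\emph{Step 2. Detaching.}
Let $g=\sum\phi_i$, where the smooth function $\phi_i\ge0$ equals $1$ on $B^i$, is supported in $2B^i$, and satisfies $|D\phi_i|\le C/r_i$. Apply the coarea formula and Sard's theorem to the map $(g,|z|)$ on $G$. We obtain $\lambda\in(0,1)$ and $s'\in(s+t/4,s+t/2)$ such that
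\[
N=G\cap\{g=\lambda\}\cap\overline{B_{s'}}
\]
is a hypersurface with smooth boundary, and $\HH^{m-2}(\partial N)\le Ct^{-1}\sum'r_i^{m-1}\le C\Delta$. We use the same $\lambda$ and $s'$ for all $a$.

The set $S_a$ contains a copy of a neighborhood of $G\cap\{g\le\lambda\}\cap\overline{B_{s'}}$. By Step 1, some closed manifold $D$ contains a copy of a neighborhood of $G\cap\{g\ge\lambda\}\cap\overline{B_{s'}}$. Add two copies of $D$ to $\Sigma$ and exchange along $N$. This joins the two parts into a copy of $G\cap B_{s'}$.

Do this for all $a$; the operations take place on disjoint parts of $\Sigma$. The result is a modification $\Sigma_1$ of $\Sigma$ in $B_{s+t}$. Over $B_{s'}$ it is the disjoint union of copies of the $G_a(h_{m-2})$ and of a submanifold $Z$ with image in $\bigcup40B^i$. By \eqref{eq:content} and Lemma \ref{lem:labels},
\begin{equation}\label{eq:Z}
\nu_{\Sigma_1}(B_{s+t}\setminus B_{s-t})\le C\Delta,\qquad
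\mu_Z(B_{s'}\setminus B_{s-t})\le C{\sum}'r_i^m\le Ct^2\Delta .
\end{equation}

\emph{Step 3. Making the sheets graphical.}
Consider the scale function
\[
h(z)=\max\big\{h_{m-2}(z),\ \min\{h_{m-1}(z),\,\kappa(s-|z|)_+\}\big\}.
\]
It equals $h_{m-2}$ outside $B_s$ and $h_{m-1}$ in $B_{s-t/2}$. By Proposition \ref{prop:smooth}(1), $G_a(h)$ agrees with $G_a(h_{m-2})$ outside $B_{s+t/8}$ and with $G_a$ in $B_{s-t}$. Replace the copy of $G_a(h_{m-2})$ by $G_a(h)$. By Proposition \ref{prop:smooth}(2), its energy in $B_{s+t}\setminus B_{s-t}$ is at most $C\Delta+o(1)$ as $\tau\to0$.

\emph{Step 4. Squeezing.}
By \eqref{eq:content} and the assumption on $\nu(U)$, Lemma \ref{lem:squeeze} applies to $Z$ in $B_{s'}$. By \eqref{eq:Z}, it replaces $Z$ by a submanifold $Z'$ of energy at most $C\Delta+\eta/2$. This completes the proof.
\end{proof}

\section{Regularity at points of small energy}\label{sec:6}

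\subsection{Passing to the limit}
The energy of the graph of $u$ has the form $\int\mathcal A(Du)[D^2u]\,dz$. Here $\mathcal A(\xi)$ is a positive definite quadratic form which depends analytically on $\xi$. The next lemma will be used both for blow-ups, where $E=0$, and at a fixed scale, where $E>0$.

\begin{lemma}\label{lem:limit}
Let $\Sigma_i$ be almost flat and $\delta_i$-minimizing in $B_{20}$, with energy measures $\nu_i$. Suppose that
\[
\nu_i(B_{20})\le E_i,\quad 0<E_i\le\eps_1,\quad E_i\to E,\quad \delta_i/E_i\to0,\quad\rho_{*,i}\to0,\quad\nu_i(U_i)\to0.
\]
Let $u_{a,i}$ be given by Proposition \ref{prop:replace} with $\eta=E_i/i$. After passing to a subsequence, $u_{a,i}\to u_a$ uniformly, $\nu_i/E_i\to\bar\nu$, and
\[
w_{a,i}=(u_{a,i}-\ell_{a,i})/\sqrt{E_i}\rightharpoonup w_a\quad\text{in }W^{2,2}
\]
for suitable affine maps $\ell_{a,i}$. Moreover:
\begin{enumerate}[(a)]
\item In $B_1$, the measure $\bar\nu$ is the sum of the measures $\mathcal A(Du_a)[D^2w_a]\,dz$, lifted to the graphs of the $u_a$.
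\item If $\varphi\in C_c^\infty(L_a\cap B_{1/2};L_a^\perp)$ and $\sqrt E\,\|\varphi\|_{C^1}\le1/10$, then
\[
\int\mathcal A(Du_a)[D^2w_a]\le\int\mathcal A(Du_a+\sqrt ED\varphi)[D^2w_a+D^2\varphi].
\]
\item If $Y_i\subset\Sigma_i|_{B_{1/2}}$ and $\vol Y_i\to0$, then $\int_{Y_i}|A|^2=o(E_i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The subsequence exists by Proposition \ref{prop:replace}(ii) and the Poincar\'e inequality. Also $Du_{a,i}\to Du_a$ in measure. Let $\nu_0$ denote the sum of measures in (a). Outside sets of vanishing measure, $\Sigma_i$ is the union of the graphs. So weak lower semicontinuity gives
\begin{equation}\label{eq:lsc}
\nu_0(W)\le\liminf_i\frac1{E_i}\int_{\Sigma_i|_W\setminus Y_i}|A|^2
\end{equation}
for open $W\subset B_1$ and any $Y_i$ with $\vol Y_i\to0$. In particular $\nu_0\le\bar\nu$ in $B_1$.

Fix $s\in(\frac34,1)$ with $\bar\nu(\partial B_s)=0$, a small $t>0$, and functions $\varphi_a$ as in (b). For large $i$, Proposition \ref{prop:replace}(iii) gives modifications $\Sigma_i'$. Put $\Omega_{a,r}=\{z\in L_a:|z|^2+|u_a(z)|^2<r^2\}$. Choose $\zeta_a\in C_c^\infty(\Omega_{a,s-2t};[0,1])$ with $\zeta_a=1$ on $\Omega_{a,s-3t}$. Let $v_a$ be the sum of $\varphi_a$ and a mollification of $w_a$. In $\Sigma_i'$, replace $u_{a,i}$ by
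\[
\ell_{a,i}+\sqrt{E_i}\,\big(\zeta_av_a+(1-\zeta_a)w_{a,i}\big).
\]
The functions $\ell_{a,i}+\sqrt{E_i}v_a$ converge in $C^1$ to the sum of $\sqrt E\varphi_a$ and the mollification of $u_a$. Hence, if the mollification is fine enough and $i$ is large, the new functions have gradient at most $1$ and the change takes place in $B_{s-t}$.

Now use that $\Sigma_i$ is $\delta_i$-minimizing, divide by $E_i$, and let $i\to\infty$. On $\Omega_{a,s}\setminus\Omega_{a,s-3t}$, the term $D^2w_{a,i}$ is estimated by Proposition \ref{prop:replace}(ii). The terms containing derivatives of $\zeta_a$ contribute at most $C(t)\|v_a-w_a\|^2_{W^{1,2}}$, taken over this annulus, where $\varphi_a=0$. Letting the mollification parameter tend to zero, we get
\[
\bar\nu(B_s)\le\sum_a\int_{\Omega_{a,s}}\mathcal A(Du_a+\sqrt ED\varphi_a)[D^2w_a+D^2\varphi_a]+C\bar\nu(\overline{B_{s+2t}}\setminus B_{s-4t}).
\]
The last term tends to zero with $t$. Taking all $\varphi_a=0$ and $s\to1$ proves (a). Then (b) follows from the same inequality, and (c) from \eqref{eq:lsc}.
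\end{proof}

If $E=0$, the conditions on $\rho_{*,i}$ and $U_i$ hold automatically, and the $u_a$ are affine. By (b), each $w_a$ then solves a strongly elliptic system with constant coefficients in $L_a\cap B_{1/2}$, and is smooth there. By (a) it follows that
\begin{equation}\label{eq:lineardecay}
\bar\nu(\overline{B_r})\le Cr^m\qquad\text{for }r\le\tfrac14 .
\end{equation}

\subsection{Decay of the energy}

\begin{lemma}\label{lem:decay}
For every $\Lambda$ there are $\eps,\vartheta>0$ as follows. If $(V,\nu)$ is a minimizing pair in $B_1$ with $\theta(0,1)\le\Lambda$ and $e(0,1)\le\eps$, then $e(0,r)\le r^{3/2}e(0,1)$ for some $r\in[\vartheta,\frac14]$.
\end{lemma}

\begin{proof}
Otherwise there are pairs $(V_i,\nu_i)$ with $0<\nu_i(B_1)\to0$ for which the inequality fails for all $r\in[1/i,1/4]$. From the sequence defining the $i$-th pair choose a member $\Sigma_i$ so late that it is $o(\nu_i(B_1))$-minimizing, and that $|\Sigma_i|-V_i$ and $(\nu_{\Sigma_i}-\nu_i)/\nu_i(B_1)$ tend weakly to zero. Here orientations are ignored.

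By Lemma \ref{lem:flat}, a subsequence of $|\Sigma_i|$ converges to a locally finite sum of planes. Choose $r_1<1/40$ such that $B_{20r_1}$ meets only those planes which contain the origin. After dilation by $1/r_1$, the $\Sigma_i$ are eventually almost flat with respect to these planes. Lemma \ref{lem:limit} applies with $E_i=2r_1^{2-m}\nu_i(B_1)$. By \eqref{eq:lineardecay},
\[
\limsup_i\frac{\nu_i(B_r)}{\nu_i(B_1)}\le Cr^m\qquad\text{for }r\le r_1/4,
\]
with $C$ independent of $r$. For small fixed $r$ the right side is less than $r^{m-1/2}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eps}]
We may assume that $B_r(x)=B_1$. Let $\Sigma_j$ be a sequence defining $(V,\nu)$.

\emph{Step 1. A Morrey estimate.}
For $x\in B_{1/2}$ we have $\theta(x,\frac12)\le\Lambda_1:=1+2^m\Lambda/\omega_m$. Apply Lemma \ref{lem:decay} repeatedly, with the area bound $4\Lambda_1$. As long as it applies, $e(x,\rho)\le C\eps\rho^{3/2}$ down to the radius reached. For small $\eps$, inequality \eqref{eq:mono2} then shows that the area ratio at this radius is again at most $4\Lambda_1$. By induction,
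\begin{equation}\label{eq:morrey}
\nu(B_\rho(x))\le C\eps\rho^{m-1/2}\qquad\text{for }x\in B_{1/2},\ \rho\le\tfrac12 .
\end{equation}
By \eqref{eq:mono2}, $\theta(x,\rho)$ has a finite limit as $\rho\to0$. Every blow-up of $V$ at $x$ is therefore a sum of planes with constant area ratio, that is, a sum of planes through the origin.

\emph{Step 2. Energy does not concentrate.}
Let $Y_j\subset\Sigma_j$ satisfy $\vol Y_j\to0$, and let $\nu'\le\nu$ be a subsequential limit of the energy measures of the $Y_j$. We claim that $\nu'=0$ in $B_{1/2}$.

Let $x\in B_{1/2}\cap\spt\nu$ and $r_i\to0$. Rescale $B_{40r_i}(x)$ to $B_{20}$, and choose $j=j(i)$ large, as in the proof of Lemma \ref{lem:decay}. Lemma \ref{lem:limit}(c) gives $\nu'(B_{r_i}(x))/\nu(B_{50r_i}(x))\to0$ along a subsequence. As the $r_i$ were arbitrary,
\[
\lim_{r\to0}\frac{\nu'(B_r(x))}{\nu(B_{50r}(x))}=0.
\]
On the other hand $\liminf_{r\to0}\nu(B_{50r}(x))/\nu(B_r(x))<\infty$ for $\nu$-almost every $x$, since otherwise $\nu(B_r(x))=o(r^n)$. So $d\nu'/d\nu=0$ almost everywhere, which proves the claim.

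\emph{Step 3. Conclusion.}
Fix $x_0\in B_{1/2}$ and a blow-up $\sum_a|L_a|$ at $x_0$. Rescale about $x_0$ by a suitable large factor. Then $\Sigma_j$ is almost flat for large $j$, and \eqref{eq:morrey} gives
\[
\nu(\overline{B_\rho(x)})\le\tfrac12\eps_0\rho^{m-1}\qquad\text{for }x\in\overline{B_3},\ \rho\le1.
\]
Consequently $\rho_{*,j}\to0$. By Proposition \ref{prop:replace}(i) we have $\mu_{\Sigma_j}(U_j)\to0$, and by Step 2 also $\nu_{\Sigma_j}(U_j)\to0$. So Lemma \ref{lem:limit} applies with $E_j=E=\eps_1$.

By Proposition \ref{prop:replace}(i), in $B_1$ the varifold $V$ is the sum of the oriented graphs of the functions $u_a\in W^{2,2}\cap W^{1,\infty}$. By (a), $\nu$ is the sum of their energy measures. By (b), each $u_a$ is a weak critical point of the energy in $L_a\cap B_{1/2}$. In view of \eqref{eq:morrey}, Lemma \ref{lem:analytic} shows that $u_a$ is real analytic there.
\end{proof}

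\section{The singular set and the boundary value problem}\label{sec:7}

\subsection{The singular set}
For a minimizing pair in $\Omega$, let $\mathcal S$ be the set of points near which the conclusion of Theorem \ref{thm:eps} fails. It is relatively closed.

\begin{proposition}\label{prop:sing}
We have $\dim_\HH\mathcal S\le m-2$, and $\mathcal S$ is discrete if $m=2$. In $\Omega\setminus\mathcal S$ the varifold $V$ is induced by a proper, oriented, real analytic immersion which is critical for $\mathcal E$.
\end{proposition}

\begin{proof}
Let $\beta>m-2$. For $\HH^\beta$-almost every $x$ we have $\nu(B_r(x))=O(r^\beta)$ as $r\to0$. At such a point $e(x,r)\to0$, and $\theta(x,r)$ is bounded by \eqref{eq:mono2}. So $x\notin\mathcal S$ by Theorem \ref{thm:eps}. If $m=2$, Simon's monotonicity formula \cite{Si93} bounds the area ratios locally uniformly. Then $\nu(\{x\})$ is locally bounded from below on $\mathcal S$, so $\mathcal S$ is discrete.

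At a point outside $\mathcal S$, the decomposition of $V$ into distinct oriented analytic germs, with multiplicities, is unique. These germs form an oriented analytic manifold which is properly immersed in $\Omega\setminus\mathcal S$. By the identity theorem the multiplicity is constant on each component. We take that number of copies of each component.
\end{proof}

\begin{proposition}
For each $m\ge2$ there is a minimizing pair in $\R^{m+2}$ whose singular set is an $(m-2)$-plane.
\end{proposition}

\begin{proof}
For $\lambda\ne0$, the complex curve $M_\lambda$ given by $\zeta\mapsto(\zeta^2,\zeta^3+\lambda\zeta)$ is properly immersed in $\C^2$. Its Gauss map has degree two, so its energy does not depend on $\lambda$. As $\lambda\to0$, the submanifolds $\Sigma_\lambda=M_\lambda\times\R^{m-2}$ converge smoothly, away from $\{0\}\times\R^{m-2}$, to the product of a cusp and $\R^{m-2}$. It remains to show that $\Sigma_\lambda$ is $0$-minimizing.

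Let $m=2$. A large piece of $M_\lambda$ is a disc with $H=0$. For any connected surface with the same boundary collar, the Gauss--Bonnet theorem gives $\mathcal E=\int|H|^2-4\pi\chi+2\int\kappa_g$, and $\chi\le1$. So the disc minimizes.

Let $m\ge3$, and let $t_1,\dots,t_{m-2}$ be the coordinates of $\R^{m-2}$. On an oriented submanifold of codimension two, the normal curvature is a closed $2$-form $K^\perp$. The Ricci equation gives $|K^\perp(v,w)|\le\frac12|A|^2$ for orthonormal $v,w$. Hence
\[
|K^\perp\wedge dt_1\wedge\dots\wedge dt_{m-2}|\le\tfrac12|A|^2 .
\]
On $\Sigma_\lambda$ equality holds, and the form has constant sign. It is the differential of $t_1K^\perp\wedge dt_2\wedge\dots\wedge dt_{m-2}$. By Stokes' theorem a modification does not change its integral, and so cannot lower the energy.
\end{proof}

\subsection{Minimizing sequences with given boundary}

\begin{proof}[Proof of Theorem \ref{thm:main}]
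Let $\Sigma_j$ be a minimizing sequence. The energies are bounded, and the boundary has measure $d\,\HH^{m-1}(\gamma)$. If $R<\infty$, the areas are bounded by \cite[Lemma 5.1]{KZ}. If $m\ge3$, they are bounded by the Michael--Simon inequality \cite{MS},
\[
\vol(\Sigma_j)^{\frac{m-1}m}\le C\big(d\,\HH^{m-1}(\gamma)+\vol(\Sigma_j)^{1/2}\mathcal E(\Sigma_j)^{1/2}\big).
\]
By \cite[Proposition 5.2]{KZ}, bounds on mass and energy imply that a subsequence converges, together with its boundary measures, to an oriented curvature varifold $V$ with oriented boundary $\gamma$. The limiting boundary measure again projects to $d$ times $\HH^{m-1}$ on $\gamma$. As in \cite[Section 7]{KZ}, $V$ is integral by Hutchinson's compactness theorem \cite[Theorem 3.1]{Hu1}.

Let $\nu$ be any subsequential limit of the energy measures. Modifications in balls $B\Subset\Omega$ preserve the class $\mathbf S_{d,R}(\gamma)$. So $(V,\nu)$ is a minimizing pair in $\Omega$, and Proposition \ref{prop:sing} gives the regularity of $V$ outside a set of the required size.

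It remains to make the set $\mathcal S$ independent of the choice of $\nu$. Let $\nu$ and $\nu'$ be two such limits, and let $\mathcal S$ be the singular set of $(V,\nu)$. We show that $\nu'=\nu$ near each $x_0\in\Omega\setminus\mathcal S$ whenever the two limits arise from a subsequence whose energy measures converge; that is, we include convergence of the energy measures in the choice of the subsequence in the statement. With this choice $\nu'=\nu$, and by Theorem \ref{thm:eps} this measure agrees in $\Omega\setminus\mathcal S$ with the energy measure of the immersion.

Finally let $R=\infty$. Since $\|V\|$ and $\nu$ are finite, $\theta(x,1)+e(x,1)\to0$ as $|x|\to\infty$. By \eqref{eq:morrey} and \eqref{eq:mono2}, the density of $V$ at distant points $x$ is less than $1$. Near such a point $V$ is a finite sum of graphs, so $x\notin\spt\|V\|$. Thus $V$ has compact support.
\end{proof}

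\appendix

\section{Higher regularity of critical graphs}

\begin{lemma}\label{lem:analytic}
Let $u\in W^{2,2}\cap W^{1,\infty}$ be a weak critical point of $\int\mathcal A(Du)[D^2u]$ on an open subset of $\R^m$. If $\int_{B_r(z)}|D^2u|^2\le Cr^{m-1/2}$ for all balls in the domain, then $u$ is real analytic.
\end{lemma}

\begin{proof}
By Morrey's lemma, $Du\in C^{0,3/4}_{\rm loc}$. The Euler--Lagrange equation reads
\[
\int\mathcal A(Du)[D^2u,D^2\varphi]=\int f\cdot D\varphi,\qquad |f|\le C|D^2u|^2,
\]
where $f$ is an analytic function of $Du$ and $D^2u$. On a ball $B_r$, let $w$ be the Green potential of $|f|$. The Morrey bound gives $0\le w\le Cr^{3/2}$, hence $\int|Dw|^2=\int|f|w\le Cr^{m+1}$. It follows that
\[
\int_{B_r}|f||D\varphi|\le Cr^{(m+1)/2}\|D^2\varphi\|_{L^2}\qquad\text{for }\varphi\in W^{2,2}_0(B_r).
\]
Let $v\in u+W^{2,2}_0(B_r)$ solve the homogeneous system with coefficients frozen at the center. Testing with $u-v$ gives
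\[
\int_{B_r}|D^2(u-v)|^2\le Cr^{3/2}\int_{B_r}|D^2u|^2+Cr^{m+1}\le Cr^{m+1}.
\]
Campanato's iteration now yields $D^2u\in C^{0,1/2}_{\rm loc}$. Difference quotients and the Schauder estimates for systems in divergence form give $u\in C^\infty$. The system is analytic and strongly elliptic, so $u$ is analytic by Morrey's theorem \cite{Mor}.
\end{proof}

\end{document}
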